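\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Sym}{\mathfrak{S}(n)}
\newcommand{\Alt}{\mathfrak{A}(n)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Price of Symmetry in Extended Formulations]{An Exponential Gap between Symmetric and Non-Symmetric Extensions of Graph Polytopes and a General Symmetrization Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

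\begin{abstract}
Yannakakis expected that asymmetry does not help much in extended formulations. For polytopes that are invariant under relabelling the nodes of a graph, the largest gap known so far is quasi-polynomial. In this paper, we show that the gap can be exponential. There is a property of graphs on $n$ nodes whose convex hull has an extended formulation of polynomial size, while all its symmetric formulations, linear or semidefinite, have size $2^{\Omega(n)}$. Moreover, we prove that the expectation is correct in an approximate sense for every invariant maximization problem. Each linear relaxation of size $N$ can be replaced by a symmetric linear relaxation of size $n^{O(\log^2(nN))}$, whose approximation ratio is worse by a factor polynomial in $\log(nN)$.
\end{abstract}
\maketitle

\section{Introduction}

Most polytopes of combinatorial optimization do not change when the $n$ nodes of the underlying graph are relabelled, and most of their known extended formulations share this symmetry. Yannakakis~\cite{Yan91} proved that symmetric formulations of the matching and the traveling salesman polytopes have exponential size, and he expressed the belief that asymmetry does not help much. The symmetry assumption was later removed for both polytopes~\cite{FMPTW15,Rot17}, by arguments tailored to them. This leaves the general question: how much larger than an arbitrary formulation can the smallest symmetric one be?

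The permutahedron $\Pi_n$ shows that symmetry has a price. Its smallest extensions have size $\Theta(n\log n)$~\cite{Goe15}, and Pashkovich~\cite{Pas14} proved that its smallest symmetric extensions have size $\Theta(n^2)$. For polytopes with one variable per node this is the worst case. If $P\subseteq\RR^n$ is invariant under coordinate permutations, then $P$ is the projection of the system
\begin{equation*}
y\in P,\qquad x=y_n\one+\sum_{k=1}^{n-1}z^k,\qquad 0\le z^k_i\le y_k-y_{k+1},\qquad \sum_{i=1}^n z^k_i=k(y_k-y_{k+1})
\end{equation*}
to the $x$-variables (compare~\cite{KTR22}). The group need not move $y$, so symmetry costs only $O(n^2)$ additional inequalities.

With one variable per edge, larger gaps occur. Kaibel, Pashkovich and Theis~\cite{KPT12} showed that the polytope of matchings with $\lfloor\log n\rfloor$ edges has extensions of polynomial size, but needs size $n^{\Omega(\log n)}$ under symmetry. To our knowledge, no gap beyond quasi-polynomial has been found for the relabelling action, and no general upper bound beyond the trivial factor $n!$. Exponential gaps are known for other groups, namely for regular polygons~\cite{GPT13} and for the parity polytope under sign changes~\cite{FSP15}. Further lower bounds for symmetric extensions can be found in~\cite{BP12,Pok26}.

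We prove one result in each direction. The first, Theorem~\ref{thm:gap}, says that exact formulations can profit exponentially from asymmetry. We exhibit an isomorphism-closed family of graphs whose convex hull has an extension of size $n^{O(1)}$, but no symmetric extension, and not even a symmetric semidefinite lift, of size $2^{o(n)}$.

The second, Theorem~\ref{thm:sym}, says that asymmetry never helps much with approximation. Let $P\subseteq\RR_+^{[n]^r}$ be any invariant polytope, where $r$ is fixed. If a relaxation of $P$ of size $N$ has approximation ratio $\alpha$ for maximizing non-negative objectives, then there is a symmetric relaxation with
\begin{equation*}
\text{size}\quad n^{O(\log^2(nN))}\qquad\text{and ratio}\quad O(\log^{3r}(nN))\cdot\alpha\,.
\end{equation*}
Thus strong inapproximability results for symmetric linear programs hold automatically for all linear programs. Some loss in the ratio is unavoidable, but we do not know whether a factor $1+\varepsilon$ would suffice.

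The closest earlier results of the second kind concern constraint satisfaction problems. For these, symmetric relaxations~\cite{LRST14}, general linear relaxations~\cite{CLRS16,KMR17} and general semidefinite relaxations~\cite{LRS15,KL26} have been compared with the Sherali--Adams and sum-of-squares hierarchies. The proofs for general relaxations plant a small instance inside a larger instance of the same problem. Our theorem keeps $n$ fixed and uses nothing about $P$ except its invariance. Its proof combines a decomposition in the style of~\cite{GLMWZ16,KMR17} with an inequality of Keller, Lifshitz and Marcus~\cite{KLM23}. Couplings of $\Sym$ with $[n]^n$, which we also use, appear in~\cite{FKLM20}.

The exponential gap is assembled from known parts as well. We cut vertices off the cube as in~\cite{AADK15}, and we turn a Boolean formula into a non-negative factorization as in~\cite{Hru12,GJW18}. The deleted vertices are the graphs of Cai, F\"urer and Immerman~\cite{CFI92}. Their hardness for symmetric linear programs follows also from the work of Atserias, Dawar and Ochremiak~\cite{ADO21}, who study programs that separate a graph property from its complement. The new point is that the \emph{convex hull} of such a property can have a small extension.

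Section~\ref{sec:def} collects definitions and known results. In Section~\ref{sec:structure} we describe symmetric lifts of subexponential size, and in Section~\ref{sec:gap} we use this to obtain the exponential gap. In Section~\ref{sec:functions} we construct one universal symmetric polytope, which serves in Section~\ref{sec:sym} to symmetrize an arbitrary relaxation.

\section{Extensions, Symmetry and Noise}\label{sec:def}

We write $\Sym$ and $\Alt$ for the symmetric and the alternating group on $[n]$. They act on $\RR^{[n]^r}$ via $(\pi x)_{\pi I}=x_I$, and in the same way on $\RR^E$, where $E=\binom{[n]}{2}$. A graph on $[n]$ is identified with its characteristic vector in $\RR^E$. For a polytope $P$ we put $\opt(P,w)=\max_{x\in P}\ip{w}{x}$.

An \emph{extension} of $P$ is a polytope $Q$ with an affine map $p$ such that $p(Q)=P$. Its \emph{size} is the number of facets of $Q$. It is \emph{symmetric} if $\Sym$ acts on $Q$ by affine maps and $p(\pi y)=\pi p(y)$. (In~\cite{Pas14} only one automorphism of $Q$ per permutation is required. Restricting $Q$ to the points fixed by all automorphisms over the identity gives an action, and does not increase the size.) Passing to slack variables, we can write an extension of size $N$ as $\cL\cap\RR^N_+$ with an affine subspace $\cL$. In the symmetric case the group then permutes the coordinates.

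A \emph{semidefinite lift} of size $M$ of a convex set $R$ is a representation $R=p(\cL\cap\mathbb{S}^M_+)$, where $\mathbb{S}^M_+$ is the cone of positive semidefinite matrices of order $M$. It is \emph{symmetric} if there is a representation $\varphi:\Sym\to\mathrm{GL}_M(\RR)$ such that all $Y\in\cL$ and $\pi\in\Sym$ satisfy
\begin{equation*}
\varphi(\pi)Y\varphi(\pi)^T\in\cL\qquad\text{and}\qquad p\bigl(\varphi(\pi)Y\varphi(\pi)^T\bigr)=\pi p(Y)\,.
\end{equation*}
Diagonal matrices turn a symmetric extension into a symmetric semidefinite lift of the same size.

We use the theorem of Yannakakis~\cite{Yan91}: if the slack matrix of a polytope, taken with respect to its vertices and any complete system of inequalities, is a sum of $N$ non-negative matrices of rank one, then the polytope has an extension of size at most $N$. We also use homogenization. Given an extension of $\cA$, the condition $f\in t\cA$ with a variable $t\ge0$ is expressed by multiplying all right-hand sides by $t$. For $t=0$ this forces all variables of the extension to vanish, since the extension is bounded.

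In Sections~\ref{sec:functions} and~\ref{sec:sym} we work with functions on $[n]^n$, with the inner product $\ip{f}{g}=\EE[fg]$ and the norm $\|f\|$ of the uniform measure. The group $\Sym$ permutes the $n$ coordinates: $\pi\omega=\omega\circ\pi^{-1}$ and $(\pi f)(\omega)=f(\pi^{-1}\omega)$. Fix an orthonormal basis $\chi_0=1,\chi_1,\dots,\chi_{n-1}$ of the functions on $[n]$. The products $\prod_i\chi_{\nu_i}(\omega_i)$ form an orthonormal basis of the functions on $[n]^n$, and $\Sym$ permutes this basis. The \emph{level} of such a product is the number of non-zero $\nu_i$. We write $f^{=d}$ and $f^{\le d}$ for the parts of $f$ of level $d$ and of level at most $d$.

The \emph{noise operator} is $(T_\rho f)(\omega)=\EE f(\omega')$, where independently for each $i$ we keep $\omega'_i=\omega_i$ with probability $\rho$, and otherwise choose $\omega'_i$ uniformly. It is self-adjoint and multiplies level $d$ by $\rho^d$.

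A \emph{restriction} is a pair $s=(S,\xi)$ with $S\subseteq[n]$ and $\xi\in[n]^S$. Its \emph{order} is $|S|$. We write $\one_s$ for the indicator function of the event $\omega_S=\xi$, and $\mu_s=n^{-|S|}$ for its probability. The next lemma is the level-$d$ inequality of~\cite[Section~1.3]{KLM23}.

\begin{lemma}\label{lem:KLM}
There is a constant $C$ with the following property. Let $a:[n]^n\to\{0,1\}$ have mean $\alpha>0$, let $L>1$, and let $1\le d\le\frac14\ln(1/\alpha)$. If $\EE[a\mid\omega_S=\xi]\le L^{|S|}\alpha$ for all restrictions $(S,\xi)$ of order at most $d$, then
\begin{equation*}
\|a^{=d}\|^2\le\alpha^2\bigl(CL^2\ln(1/\alpha)/d\bigr)^d\,.
\end{equation*}
\end{lemma}

\section{Symmetric Lifts of Subexponential Size}\label{sec:structure}

The result of this section follows the method of~\cite{FSP15,LRST14}. We include the proof because we need degrees linear in $n$. A function on $\Alt$ has \emph{degree} at most $d$ if it is a polynomial of degree at most $d$ in the entries of the permutation matrix.

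\begin{theorem}\label{thm:sos}
Let $1\le d\le n/8$, and let $R$ have a symmetric semidefinite lift of size $M<(n/8d)^d$. If $x\in R$ and $\ell$ is an affine function that is non-negative on $R$, then $\pi\mapsto\ell(\pi x)$ is, on $\Alt$, a sum of squares of functions of degree at most $d$.
\end{theorem}

For the representation theory used below see~\cite{Sag01}. We denote by $\lambda'$ the transpose of a partition $\lambda$.

\begin{lemma}\label{lem:dim}
Let $1\le d\le n/8$. If a partition $\lambda$ of $n$ satisfies $\lambda_1,\lambda_1'\le n-d$, then the corresponding irreducible representation has dimension at least $(n/8d)^d$.
\end{lemma}
\begin{proof}
We may assume $\lambda_1\ge\lambda_1'$. Suppose first that $\lambda_1\ge n/8$. Take a subdiagram consisting of the first row and $d$ further cells. These cells lie in the first $d$ columns. After placing $1,\dots,d$ at the start of the first row, we may send any $d$ of the remaining $\lambda_1$ numbers to the lower cells and still complete a standard tableau. By the branching rule, the dimension is at least $\binom{\lambda_1}{d}\ge(n/8d)^d$.

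If $\lambda_1<n/8$, then all hooks are shorter than $n/4$. The hook length formula gives dimension at least $n!/(n/4)^n\ge(4/\eu)^n\ge\eu^{n/(8\eu)}\ge(n/8d)^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Choose a point $Y$ of the lift with $p(Y)=x$, and put $Y_\pi=\varphi(\pi)Y\varphi(\pi)^T$. Let $\cL'\subseteq\cL$ be the affine hull of these matrices, and let $V$ be the sum of their ranges. The average of the $Y_\pi$ is positive definite on $V$. So the problem of minimizing $\ell\circ p$ over $\cL'\cap\mathbb{S}^M_+$, regarded as a semidefinite program on $V$, is strictly feasible. Its value $\mu$ is non-negative. By duality there is $B\succeq0$ with $\ell(p(Z))=\ip{B}{Z}+\mu$ for all $Z\in\cL'$. Hence
\begin{equation*}
\ell(\pi x)=\bigl\|B^{1/2}\varphi(\pi)Y^{1/2}\bigr\|_F^2+\mu\,.
\end{equation*}

It remains to show that the entries of $\varphi(\pi)$ have degree at most $d$ on $\Alt$. By Lemma~\ref{lem:dim}, every irreducible constituent $\lambda$ of $\varphi$ has $\lambda_1>n-d$ or $\lambda'_1>n-d$. Transposing $\lambda$ does not change the restriction to $\Alt$, so we may assume the former. By Young's rule, $\lambda$ then occurs in the permutation representation on $d$-tuples of distinct nodes. The matrix entries of that representation are monomials of degree $d$.
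\end{proof}

\section{A Graph Polytope with an Exponential Gap}\label{sec:gap}

For a graph $G$ consider the affine function
\begin{equation*}
\dist(x,G)=\sum_{e\in G}(1-x_e)+\sum_{e\in E\setminus G}x_e\,.
\end{equation*}

\begin{theorem}\label{thm:gap}
There is $c>0$ such that for every large $n$ there is a family of graphs on $[n]$, closed under isomorphism, whose convex hull $P$ has the following properties.
\begin{enumerate}
\item The polytope $P$ has an extension of size $n^{O(1)}$.
\item Every symmetric extension and every symmetric semidefinite lift of $P$ has size greater than $2^{cn}$.
\end{enumerate}
In fact, there is a graph $G_1$ with $\dist(x,G_1)\ge1$ on $P$ such that every set $R\supseteq P$ with a symmetric semidefinite lift of size at most $2^{cn}$ satisfies $\inf_{x\in R}\dist(x,G_1)\le0$.
\end{theorem}

Let us define the family. A \emph{gadget graph} is a graph with the following two properties.
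\begin{enumerate}
\item[(G1)] Every node has degree $0$, $3$ or $5$. No two nodes of degree $3$ are adjacent. Every node of degree $5$ has exactly one neighbour of degree $5$, and the two are called a \emph{pair}.
\item[(G2)] The neighbours of a node of degree $3$ lie in three different pairs, called its \emph{triple}. Every triple that occurs belongs to exactly four nodes of degree $3$. The neighbourhoods of any two of these four differ in exactly two of the three pairs.
\end{enumerate}
Mark one node in each pair. The four nodes of a triple have numbers of marked neighbours of equal parity, which we call the parity of the triple. They realize all four neighbourhoods of this parity. So each of the six nodes in the three pairs is adjacent to exactly two of them, and consequently every pair lies in exactly two triples. Moving a mark therefore changes the parity of two triples, and the sum of all parities modulo $2$ does not depend on the marking.

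Let $\cF$ be the set of gadget graphs on $[n]$ for which this sum is odd. It is closed under isomorphism. We take $P$ to be the convex hull of all graphs on $[n]$ that are \emph{not} in $\cF$.

\begin{lemma}\label{lem:facets}
We have $P=\{x\in[0,1]^E:\dist(x,G)\ge1\text{ for all }G\in\cF\}$.
\end{lemma}
\begin{proof}
The right-hand side contains $P$. Consider an objective $w$, and let $G$ be a vertex of the cube that maximizes it. If $G\notin\cF$, both sets have optimum $\ip{w}{G}$. Suppose that $G\in\cF$. On the cube we have $\ip{w}{x}=\ip{w}{G}-\sum_e|w_e|\,|x_e-G_e|$, so the optimum over the right-hand side is at most $\ip{w}{G}-\min_e|w_e|$. This value is attained by a graph that differs from $G$ in one edge. That graph has a node of degree $1$, $2$, $4$ or $6$, and thus lies in $P$.
\end{proof}

\begin{lemma}\label{lem:upper}
The polytope $P$ has an extension of size $n^{O(1)}$.
\end{lemma}
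\begin{proof}
Conditions (G1) and (G2) are first-order statements about the graph, so they are expressed by Boolean formulas of polynomial size. Now we break the symmetry. Mark the larger node of each pair, and let each triple be represented by the smallest of its four nodes. For each $i\in[n]$, the statement that $i$ represents an odd triple is first-order in the graph and the order of $[n]$. The parity of $n$ bits has a formula of size $O(n^2)$. Hence membership in $\cF$ is expressed by an AND/OR formula with $t=n^{O(1)}$ leaves, each leaf being a literal.

Following~\cite{KW90}, take graphs $x\notin\cF$ and $G\in\cF$, and walk from the root of the formula to a leaf. At an AND gate pass to the first child that is false on $x$, and at an OR gate to the first child that is true on $G$. The current subformula is always false on $x$ and true on $G$. So at the leaf $l$ we find an edge $e_l$ with $x_{e_l}\ne G_{e_l}$. Each step depends on only one of the two graphs. Thus the pairs $(x,G)$ that reach $l$ form a product set $X_l\times\cF_l$, and
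\begin{equation*}
\dist(x,G)-1=\sum_{l=1}^{t}\one_{X_l}(x)\one_{\cF_l}(G)\sum_{e\ne e_l}\bigl(x_e(1-G_e)+(1-x_e)G_e\bigr)\,.
\end{equation*}
This is a sum of at most $2t|E|$ non-negative matrices of rank one. The inequalities of the cube need $2|E|$ more. By Lemma~\ref{lem:facets}, the theorem of Yannakakis applies.
\end{proof}

We turn to the lower bound. Let $m$ be the largest even integer with $14m\le n$. There is a constant $\eta\in(0,1)$ such that, for all large even $m$, some simple cubic graph $H$ on $m$ nodes has $|\delta(U)|\ge\eta|U|$ for all node sets with $|U|\le m/2$~\cite{Bol88}. Here $\delta(U)$ is the set of edges leaving $U$. Fix $q\in\{0,1\}^{V(H)}$ with an odd sum, and write $q(U)=\sum_{v\in U}q_v$.

For $z\in\{\pm1\}^{E(H)}$ and $F\subseteq E(H)$ put $z^F=\prod_{e\in F}z_e$. We say that $z$ \emph{satisfies} $v$ if $z^{\delta(v)}=(-1)^{q_v}$. The next lemma is due to Grigoriev~\cite{Gri01}; we repeat the short proof.

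\begin{lemma}\label{lem:grigoriev}
For large $m$ there is a linear functional $\pE$ on the functions of $z$ such that
\begin{enumerate}
\item $\pE1=1$, and $\pE g^2\ge0$ for all polynomials $g$ of degree at most $\eta m/10$,
\item $\pE g=0$ if, for some $v$, the function $g$ depends only on $(z_e)_{e\in\delta(v)}$ and vanishes whenever $z$ satisfies $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\pE z^F=(-1)^{q(U)}$ if $F=\delta(U)$ for a set with $|U|<m/2$, and $\pE z^F=0$ otherwise. The set $U$ is unique because $H$ is connected.

Call two sets of at most $\eta m/10$ edges equivalent if their symmetric difference is a cut. In each class fix a member $F_0$. Every $F$ in the class has $F\triangle F_0=\delta(U_F)$ with $|U_F|\le m/5$, by expansion. For $F,F'$ in the same class we have $|U_F\triangle U_{F'}|<m/2$, and so $\pE z^Fz^{F'}=(-1)^{q(U_F)}(-1)^{q(U_{F'})}$. For $F,F'$ in different classes the value is $0$. Hence the matrix $(\pE z^Fz^{F'})$ is block diagonal with positive semidefinite blocks. This proves the first property.

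A set $F\subseteq\delta(v)$ is a cut if and only if $F\triangle\delta(v)$ is one. In this case the small sides of the two cuts have at most $3/\eta$ nodes and differ exactly in $v$. Thus $\pE z^Fz^{\delta(v)}=(-1)^{q_v}\pE z^F$. A function as in the second property equals $g\cdot(1-(-1)^{q_v}z^{\delta(v)})/2$, so $\pE g=0$.
\end{proof}

Let $G_1$ be the following graph from~\cite{CFI92}. For each $e\in E(H)$ it has two adjacent nodes $(e,1)$ and $(e,-1)$. For each $v\in V(H)$ it has four nodes $(v,a)$, one for each $a\in\{\pm1\}^{\delta(v)}$ with product $(-1)^{q_v}$. The node $(v,a)$ is joined to the three nodes $(e,a_e)$. These are $7m$ nodes, and the remaining nodes of $[n]$ are isolated. Define $G_0$ in the same way with $0$ in place of $q$. We use the same nodes of $[n]$ for the pairs, and for each $v$ the same set of four nodes. Both graphs are gadget graphs. Marking the nodes $(e,-1)$ shows that $G_1\in\cF$ and $G_0\notin\cF$.

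As in~\cite{OWWZ14}, we associate with $z$ an attempted isomorphism $\pi_z$ from $G_0$ to $G_1$. It maps $(e,b)$ to $(e,z_eb)$. If $z$ satisfies $v$, it maps the node $(v,a)$ of $G_0$ to the node $(v,(a_ez_e)_e)$ of $G_1$. Otherwise it fixes the four nodes belonging to $v$. On a fixed set of $7m$ isolated nodes we let $\pi_z$ act by a second copy of this permutation, and we let it fix all other nodes. Then $\pi_z\in\Alt$, and each entry of its matrix depends on at most three of the variables $z_e$.

The graphs $\pi_zG_0$ and $G_1$ have the same edges inside pairs. Every other edge of either graph has exactly one endpoint belonging to a node $v$ of $H$. Therefore
\begin{equation*}
\dist(\pi_zG_0,G_1)=\sum_{v\in V(H)}g_v(z)\,,
\end{equation*}
where $g_v$ depends only on $(z_e)_{e\in\delta(v)}$ and vanishes if $z$ satisfies $v$. By Lemma~\ref{lem:grigoriev}, the functional $\pE$ takes the value $0$ on this sum.

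Now let $d=\lfloor\eta m/30\rfloor$, so that $d=\Omega(n)$ and $n/8d>2$. Let $R\supseteq P$ have a symmetric semidefinite lift of size at most $2^d$, and suppose that $\dist(x,G_1)\ge\varepsilon>0$ on $R$. Apply Theorem~\ref{thm:sos} to the point $G_0$. It shows that $\dist(\pi_zG_0,G_1)-\varepsilon$ is a sum of squares of polynomials in $z$ of degree at most $3d\le\eta m/10$. Applying $\pE$ gives $-\varepsilon\ge0$. This contradiction and Lemma~\ref{lem:upper} prove Theorem~\ref{thm:gap}.

\section{A Symmetric Relaxation of the Bounded Functions}\label{sec:functions}

The pairing $\ip{a}{T_\rho b}$ of two functions $a,b:[n]^n\to[0,1]$ is non-negative. The obvious linear proof of this fact uses $n^n$ inequalities $a(\omega)\ge0$. The main result of this section is that, for small $\rho$, a much smaller symmetric linear program proves it up to a tiny error.

\begin{theorem}\label{thm:universal}
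There is a constant $c_0>0$ with the following property. Let $n\ge2$, let $k\ge\ln n$ be an integer, and put $D=k^2+k$ and $\rho=c_0/k^3$. Then there is a polytope $\cA$ of functions on $[n]^n$, with a symmetric extension of size $n^{O(k^2)}$, such that
\begin{enumerate}
\item[(a)] $a^{\le D}\in\cA$ for every $a:[n]^n\to[0,1]$,
\item[(b)] $\ip{f}{T_\rho b}\ge-8\eu^{-k/2}$ for all $f\in\cA$ and all $b:[n]^n\to[0,1]$.
\end{enumerate}
\end{theorem}

We take $c_0=1/(17C_1)$, where $C_1=\max\{64C,\eu^4\}$ and $C$ is the constant of Lemma~\ref{lem:KLM}. We abbreviate $T=T_\rho$. From now on $s=(S,\xi)$ ranges over the restrictions of order between $1$ and $k$. There are at most $n^{2k}$ of them.

\begin{lemma}\label{lem:peel}
Every $a:[n]^n\to\{0,1\}$ can be written as
\begin{equation*}
a=a^\circ+\sum_{s\in\Sigma}\one_sa_s\qquad\text{with}\qquad\sum_{s\in\Sigma}\mu_s\le\frac14\,.
\end{equation*}
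Here $\Sigma$ is a set of restrictions, the functions $a^\circ$ and $a_s$ take values in $\{0,1\}$, the function $a_s$ does not depend on the coordinates in $S$, and
\begin{equation}\label{eq:alternative}
\|a^\circ\|\le\eu^{-k/2}\qquad\text{or}\qquad\big\|T_{\sqrt\rho}(a^\circ-\EE a^\circ)\big\|\le\tfrac14\EE a^\circ\,.
\end{equation}
\end{lemma}
\begin{proof}
Put $L=4(k+1)$, and start with $a^\circ=a$. Suppose that the current mean $\alpha=\EE a^\circ$ exceeds $\eu^{-k}$, and that some $s$ has $\EE[a^\circ\mid\omega_S=\xi]>L^{|S|}\alpha$. Then add $s$ to $\Sigma$, let $a_s$ be $a^\circ$ with $\omega_S$ set to $\xi$, and replace $a^\circ$ by $(1-\one_s)a^\circ$. Repeat this as long as possible. No restriction is chosen twice.

A step lowers the mean by more than $L\mu_s\alpha$. Hence $L\mu_s<1$, and the step multiplies the mean by at most $\eu^{-L\mu_s}$. Before the last step the mean still exceeds $\eu^{-k}$. Thus $\sum_{s\in\Sigma}L\mu_s\le k+1$.

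If at the end $\alpha\le\eu^{-k}$, the first alternative in~\eqref{eq:alternative} holds. Otherwise we claim that $\|(a^\circ)^{=d}\|^2\le\alpha^2(C_1k^3)^d$ for all $d\ge1$. For $d\le\frac14\ln(1/\alpha)$ we have $d\le k$, so the claim follows from Lemma~\ref{lem:KLM}. For larger $d$ we have $\|(a^\circ)^{=d}\|^2\le\alpha\le\alpha^2\eu^{4d}$. Therefore
\begin{equation*}
\big\|T_{\sqrt\rho}(a^\circ-\alpha)\big\|^2\le\alpha^2\sum_{d\ge1}17^{-d}=\alpha^2/16\,.\qedhere
\end{equation*}
\end{proof}

Let $V$ be the space of functions $f$ with $f=f^{\le D}$, and let $m\le n^{2D}$ be its dimension. We represent elements of $V$ by their coefficients in the product basis, so that $\Sym$ permutes the variables.

\begin{lemma}\label{lem:ball}
There is a polytope $\cU\subseteq V$, with a symmetric extension of size $O(m^2)$, that contains the unit ball and is contained in the ball of radius $2$.
\end{lemma}
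\begin{proof}
For each coefficient $y_\nu$ take a new variable $t_\nu$. Impose $\sum_\nu t_\nu\le1$, and $t_\nu\ge2\theta y_\nu-\theta^2$ for all $\theta\in\{j/m:-m\le j\le m\}$. A point of the unit ball is feasible with $t_\nu=y_\nu^2$. Conversely, $\theta=0$ and $\theta=\pm1$ give $0\le t_\nu\le1$ and $|y_\nu|\le1$. The value $\theta$ nearest to $y_\nu$ gives $t_\nu\ge y_\nu^2-1/(4m^2)$. So $\sum_\nu y_\nu^2\le1+1/(4m)$.
\end{proof}

For a function $f$ and a restriction $s$, define $f^s$ by applying the noise to the coordinates in $S$ only, and then setting $\omega_S=\xi$. We regard $f^s$ again as a function on $[n]^n$. The map $f\mapsto f^s$ is linear and has the following properties.
\begin{enumerate}
\item[(R1)] If $0\le f\le1$, then $0\le f^s\le1$. Moreover $\|f^s\|\le\mu_s^{-1/2}\|f\|\le n^{k/2}\|f\|$ for every $f$.
\item[(R2)] The function $(f^s)^{\le D-k}$ depends only on $f^{\le D}$, since the level of a basis function drops by at most $|S|$.
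\item[(R3)] If $g$ does not depend on the coordinates in $S$, then $\ip{\one_sg}{Tf}=\mu_s\ip{g}{Tf^s}$. Indeed, setting $\omega_S=\xi$ in $Tf$ gives $Tf^s$.
\end{enumerate}

Let us construct polytopes $\cA_0,\dots,\cA_k\subseteq\cU$, which imitate Lemma~\ref{lem:peel}. Put $\cA_0=\cU$. A function $f\in\cU$ belongs to $\cA_{j+1}$ if there are $f^\circ\in\cU$, functions $h,h',f_s,g_s\in V$ and numbers $\gamma,t_s\ge0$, where $f_s$ does not depend on the coordinates in $S$, such that
\begin{align}
&f=f^\circ+\sum_s(\one_sf_s)^{\le D},\qquad f_s\in t_s\cA_j,\qquad\sum_s\mu_st_s\le\tfrac14\,,\label{eq:A1}\\
&f^\circ=\gamma+h+h',\qquad\EE h=0,\qquad T_{\sqrt\rho}h\in\tfrac{\gamma}{4}\,\cU,\qquad h'\in\eu^{-k/2}\cU\,,\label{eq:A2}\\
&g_s\in\cA_j,\qquad g_s^{\le D-k}=\bigl((f^\circ)^s\bigr)^{\le D-k}\,.\label{eq:A3}
\end{align}
After homogenization, all these conditions are linear, and all variables are bounded. A permutation $\pi$ maps $s$ to the restriction $\pi s=(\pi S,\xi\circ\pi^{-1})$, and we have $\pi\one_s=\one_{\pi s}$ and $\pi(f^s)=(\pi f)^{\pi s}$. So the system is invariant if $\pi$ sends the variables indexed by $s$ to those indexed by $\pi s$, and acts on them as it does on the extension of $\cA_j$.

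The system uses at most $2n^{2k}$ copies of the extension of $\cA_j$, four copies of that of $\cU$, and at most $n^{2k}+2$ further inequalities. Hence $\cA=\cA_k$ has a symmetric extension of size $n^{O(k^2)}$.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Every function with values in $[0,1]$ is a convex combination of functions with values in $\{0,1\}$. So in each inductive step below it suffices to treat the latter.

(a) We show by induction that $a^{\le D}\in\cA_j$. This is clear for $j=0$. For the step, decompose $a$ by Lemma~\ref{lem:peel}. Put $f^\circ=(a^\circ)^{\le D}$. For $s\in\Sigma$ put $t_s=1$ and $f_s=a_s^{\le D}$, and for the other restrictions put $t_s=0$ and $f_s=0$. The functions $\one_s$ and $a_s$ depend on disjoint sets of coordinates, so $(\one_sa_s)^{\le D}=(\one_sf_s)^{\le D}$. This gives~\eqref{eq:A1}.

If the first alternative of~\eqref{eq:alternative} holds, we satisfy~\eqref{eq:A2} with $\gamma=0$, $h=0$ and $h'=f^\circ$. Otherwise we take $\gamma=\EE a^\circ$, $h=f^\circ-\gamma$ and $h'=0$. Finally, $g_s=((a^\circ)^s)^{\le D}$ satisfies~\eqref{eq:A3}, by (R1), (R2) and induction.

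(b) Let $\delta_j$ be the smallest non-negative number with $\ip{f}{Tb}\ge-\delta_j$ for all $f\in\cA_j$ and all $b:[n]^n\to[0,1]$. Clearly $\delta_0\le2$. Since $n\le\eu^k$ and $\rho\le\eu^{-2}$, we have
\begin{equation*}
\theta:=4n^{k/2}\rho^{D-k}\le4\eu^{-3k^2/2}\le2\eu^{-k/2}\,.
\end{equation*}
Take $f\in\cA_{j+1}$ and $b:[n]^n\to\{0,1\}$, and write $b=b^\circ+\sum_{s\in\Sigma}\one_sb_s$ as in Lemma~\ref{lem:peel}. Then
\begin{equation}\label{eq:three}
\ip{f}{Tb}=\ip{f^\circ}{Tb^\circ}+\sum_{s\in\Sigma}\ip{f^\circ}{T(\one_sb_s)}+\sum_s\ip{(\one_sf_s)^{\le D}}{Tb}\,.
\end{equation}

The first term is at least $-2\eu^{-k/2}$. If $\|b^\circ\|\le\eu^{-k/2}$, this follows from $\|f^\circ\|\le2$. Otherwise put $\beta=\EE b^\circ$. By~\eqref{eq:alternative} and~\eqref{eq:A2},
\begin{equation*}
\ip{\gamma+h}{Tb^\circ}=\gamma\beta+\ip{T_{\sqrt\rho}h}{T_{\sqrt\rho}(b^\circ-\beta)}\ge\gamma\beta-\frac\gamma2\cdot\frac\beta4\ge0\,,
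\end{equation*}
and $\ip{h'}{Tb^\circ}\ge-2\eu^{-k/2}$.

Consider a term of the first sum. By (R3) it equals $\mu_s\ip{(f^\circ)^s}{Tb_s}$. The difference $(f^\circ)^s-g_s$ has norm at most $4n^{k/2}$ by (R1), and it has only levels above $D-k$ by~\eqref{eq:A3}. So the term is at least
\begin{equation*}
\mu_s\bigl(\ip{g_s}{Tb_s}-\theta\bigr)\ge-\mu_s(\delta_j+\theta)\,.
\end{equation*}

Consider a term of the second sum. We have $\|\one_sf_s\|\le2t_s\mu_s^{1/2}\le2t_s\mu_sn^{k/2}$, and the part of $Tb$ above level $D$ has norm at most $\rho^D$. Omitting the truncation therefore changes the term by at most $t_s\mu_s\theta$. By (R3) and (R1), the term is at least
\begin{equation*}
\mu_s\ip{f_s}{Tb^s}-t_s\mu_s\theta\ge-t_s\mu_s(\delta_j+\theta)\,.
\end{equation*}

Thus each of the two sums in~\eqref{eq:three} is at least $-(\delta_j+\theta)/4$, and we obtain $\delta_{j+1}\le\delta_j/2+3\eu^{-k/2}$. Hence $\delta_k\le2^{1-k}+6\eu^{-k/2}\le8\eu^{-k/2}$.
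\end{proof}

\section{Symmetrization of Linear Relaxations}\label{sec:sym}

\begin{theorem}\label{thm:sym}
For every $r\ge1$ there is a constant $C_r$ such that the following holds for all $n\ge4r$. Let $P\subseteq\RR_+^{[n]^r}$ be a non-empty polytope invariant under $\Sym$, and let $R\supseteq P$ be any polytope with an extension of size $N\ge1$. Then there is a polytope $K\supseteq P$, with a symmetric extension of size at most $n^{C_r\ln^2(nN)}$, such that every $w\in\RR_+^{[n]^r}$ satisfies
\begin{equation*}
\opt(K,w)\le C_r\ln^{3r}(nN)\cdot\frac1{n!}\sum_{\sigma\in\Sym}\opt(R,\sigma w)\,.
\end{equation*}
\end{theorem}

In other words, $K$ competes on each instance with the average performance of $R$ on the relabelled copies of that instance.

We begin with normalizations. The maximum of a coordinate over $P$ is constant on each orbit of coordinates. After rescaling the orbits we may assume that it is $1$ on an invariant set $J\subseteq[n]^r$, and $0$ elsewhere. Replace $R$ by its intersection with the box $[0,1]^J\times\{0\}$. This adds at most $2n^r$ inequalities, and we write $N$ for the new size. From now on we work in $\RR^J$.

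Write $R=p(\cL\cap\RR^N_+)$, and choose a \emph{section}, that is, a point $A(x)\in\cL\cap\RR_+^N$ with $p(A(x))=x$ for every vertex $x$ of $P$. If a coordinate vanishes at all these points, we set it to zero in the extension and delete it. This can only shrink $R$, and keeps $P\subseteq R$. We scale the remaining coordinates so that
\begin{equation}\label{eq:scale}
\max_xA_j(x)=1\qquad\text{for all }j\in[N]\,.
\end{equation}
Put $k=\lceil2\ln(9Nn^{2r})\rceil$, and take $D$, $\rho$ and $\cA$ from Theorem~\ref{thm:universal}. Again $T=T_\rho$.

For $\omega\in[n]^n$, let $\kappa_\omega$ be the uniform distribution on those $\sigma\in\Sym$ that satisfy $\sigma(i)=\omega_i$ whenever the value $\omega_i$ occurs only once in $\omega$. For $u\in\RR^J$ define a function with values in $\RR^J$ by
\begin{equation*}
\tilde u(\omega)=\EE_{\sigma\sim\kappa_\omega}\,\sigma u\,.
\end{equation*}
If $\sigma$ has law $\kappa_\omega$, then $\sigma\pi^{-1}$ has law $\kappa_{\pi\omega}$. This has two consequences. First, if $\omega$ is uniform and $\sigma\sim\kappa_\omega$, then $\sigma$ is uniform. Second, $\widetilde{\pi u}=\pi\tilde u$, where on the right $\pi$ acts on the argument $\omega$ only. We apply $T$ and truncations to vector-valued functions coordinate by coordinate, and we sum inner products over the coordinates.

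\begin{lemma}\label{lem:stable}
For all $w,u\in\RR^J_+$ we have $\ip{\tilde w}{T\tilde u}\ge(\rho/22)^r\ip{w}{u}$.
\end{lemma}
\begin{proof}
Let $\omega$ be uniform, let $\omega'$ be its noisy copy, and draw $\sigma\sim\kappa_\omega$ and $\sigma'\sim\kappa_{\omega'}$ independently. By non-negativity,
\begin{equation*}
\ip{\tilde w}{T\tilde u}=\EE\ip{\sigma w}{\sigma'u}\ge\sum_{I\in J}w_Iu_I\Pr[\sigma I=\sigma'I]\,.
\end{equation*}
Fix $I$, which involves at most $r$ nodes. With probability at least $\rho^r(1-r/n)^r\ge(3\rho/4)^r$, the noise keeps the values of these nodes and these values are distinct. Given this, all other nodes avoid these values in both $\omega$ and $\omega'$ with probability at least $(1-2r/n)^n\ge16^{-r}$. If all this happens, then $\sigma I=\sigma'I$.
\end{proof}

We define $K$ as the set of all $u\in[0,1]^J$ for which there is $Y=(Y_1,\dots,Y_N)\in\cA^N$ with
\begin{equation}\label{eq:K}
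Y(\omega)\in\cL\qquad\text{and}\qquad p(Y(\omega))=\tilde u^{\le D}(\omega)\qquad\text{for all }\omega\in[n]^n\,.
\end{equation}
The conditions~\eqref{eq:K} are linear equations in $u$ and $Y$. They are preserved when $(u,Y)$ is replaced by $(\pi u,\pi Y_1,\dots,\pi Y_N)$. Note that the group does not have to act on $\cL$. Hence $K$ has a symmetric extension of size $N\cdot n^{O(k^2)}+2n^r$, as required.

Let us check that $K$ contains every vertex $x$ of $P$. The function $a(\omega)=\EE_{\sigma\sim\kappa_\omega}A(\sigma x)$ takes values in $\cL\cap[0,1]^N$, and $p(a(\omega))=\tilde x(\omega)$. Truncation is linear and fixes constant functions, so it preserves affine equations. Thus $Y=a^{\le D}$ satisfies~\eqref{eq:K} with $u=x$. It lies in $\cA^N$ by Theorem~\ref{thm:universal}(a).

It remains to bound $\opt(K,w)$. We may assume that $w\in\RR^J_+$ has coordinate sum $1$. Put $\beta_\sigma=\opt(R,\sigma w)$, and let $\beta$ be the average of these numbers. We have $n^{-r}\le\beta_\sigma\le1$, because $R$ lies in the box and every coordinate in $J$ attains the value $1$ on $P$. By linear programming duality there are vectors $B_\sigma\in\RR^N_+$ with
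\begin{equation}\label{eq:dual}
\ip{B_\sigma}{y}=\beta_\sigma-\ip{\sigma w}{p(y)}\qquad\text{for all }y\in\cL\,.
\end{equation}
Substituting $y=A(x)$ and using~\eqref{eq:scale}, we see that $B_\sigma\in[0,1]^N$. So the function $b(\omega)=\EE_{\sigma\sim\kappa_\omega}B_\sigma$ also takes values in $[0,1]^N$.

Let $u\in K$, and let $Y$ be as in~\eqref{eq:K}. The function $TY$ takes values in $\cL$, and $p\circ TY=T\tilde u^{\le D}$. Apply~\eqref{eq:dual} to $y=(TY)(\omega)$, and average over a uniform $\omega$ and $\sigma\sim\kappa_\omega$. By Theorem~\ref{thm:universal}(b),
\begin{equation*}
\beta-\ip{\tilde w}{T\tilde u^{\le D}}=\ip{b}{TY}=\sum_{j=1}^N\ip{Y_j}{Tb_j}\ge-8N\eu^{-k/2}\,.
\end{equation*}
Since $\|\tilde w\|\le1$ and $\|\tilde u\|\le n^{r/2}$, omitting the truncation changes the left-hand side by at most $\rho^Dn^{r/2}\le\eu^{-k/2}n^{r/2}$. Lemma~\ref{lem:stable} and the choice of $k$ now give
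\begin{equation*}
(\rho/22)^r\ip{w}{u}\le\beta+(8N+n^{r/2})\eu^{-k/2}\le\beta+n^{-r}\le2\beta\,.
\end{equation*}
As $1/\rho=O(k^3)$, this completes the proof of Theorem~\ref{thm:sym}.

\medskip
The \emph{ratio} of a polytope $R\supseteq P$ is the infimum of all $\alpha$ with $\opt(R,w)\le\alpha\opt(P,w)$ for all $w\ge0$. Since $\opt(P,\sigma w)=\opt(P,w)$, the ratio of $K$ is at most $C_r\ln^{3r}(nN)$ times that of $R$. Applying this with $\ln N\le n^{c/(7r)}$, we can remove the symmetry assumption from lower bounds.

\begin{corollary}
Fix $r$ and $c>0$, let $n$ be large, and let $P\subseteq\RR_+^{[n]^r}$ be a non-empty invariant polytope. Suppose that every polytope $K\supseteq P$ with a symmetric extension of size at most $\exp(n^c)$ has ratio at least $n^c$. Then every polytope $R\supseteq P$ with an extension of size at most $\exp(n^{c/(7r)})$ has ratio at least $n^{c/2}$.
\end{corollary}

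Theorem~\ref{thm:gap} shows the limits of such statements. For the polytope constructed there, list each variable $x_e$ together with $1-x_e$. This gives an invariant polytope in $\RR_+^{[n]^3}$, on which both $\dist(x,G_1)$ and $|E|-\dist(x,G_1)$ are linear objectives with non-negative coefficients, and the proof in Section~\ref{sec:gap} applies to it unchanged. By the first objective, Theorem~\ref{thm:sym} has no analogue for minimization, with any finite factor. By the second, the factor in Theorem~\ref{thm:sym} cannot be lowered to $1$ at subexponential size. We leave open whether it can be lowered to $1+\varepsilon$ at quasi-polynomial size, and where between $2^{\Omega(n)}$ and $n!$ the largest exact gap lies.

\begin{thebibliography}{99}
\bibitem{AADK15} G.~Angulo, S.~Ahmed, S.~S. Dey, V.~Kaibel. Forbidden vertices. \emph{Math. Oper. Res.} 40 (2015).
\bibitem{ADO21} A.~Atserias, A.~Dawar, J.~Ochremiak. On the power of symmetric linear programs. \emph{J. ACM} 68 (2021).
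\bibitem{Bol88} B.~Bollob\'as. The isoperimetric number of random regular graphs. \emph{European J. Combin.} 9 (1988).
\bibitem{BP12} G.~Braun, S.~Pokutta. An algebraic approach to symmetric extended formulations. arXiv:1206.6318.
\bibitem{CFI92} J.-Y. Cai, M.~F\"urer, N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica} 12 (1992).
\bibitem{CLRS16} S.~O. Chan, J.~R. Lee, P.~Raghavendra, D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. \emph{J. ACM} 63 (2016).
\bibitem{FSP15} H.~Fawzi, J.~Saunderson, P.~A. Parrilo. Equivariant semidefinite lifts and sum-of-squares hierarchies. \emph{SIAM J. Optim.} 25 (2015).
\bibitem{FKLM20} Y.~Filmus, G.~Kindler, N.~Lifshitz, D.~Minzer. Hypercontractivity on the symmetric group. arXiv:2009.05503.
\bibitem{FMPTW15} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, R.~de~Wolf. Exponential lower bounds for polytopes in combinatorial optimization. \emph{J. ACM} 62 (2015).
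\bibitem{Goe15} M.~X. Goemans. Smallest compact formulation for the permutahedron. \emph{Math. Program.} 153 (2015).
\bibitem{GJW18} M.~G\"o\"os, R.~Jain, T.~Watson. Extension complexity of independent set polytopes. \emph{SIAM J. Comput.} 47 (2018).
\bibitem{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.} 45 (2016).
\bibitem{GPT13} J.~Gouveia, P.~A. Parrilo, R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38 (2013).
\bibitem{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259 (2001).
\bibitem{Hru12} P.~Hrube\v{s}. On the nonnegative rank of distance matrices. \emph{Inform. Process. Lett.} 112 (2012).
\bibitem{KPT12} V.~Kaibel, K.~Pashkovich, D.~O. Theis. Symmetry matters for sizes of extended formulations. \emph{SIAM J. Discrete Math.} 26 (2012).
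\bibitem{KW90} M.~Karchmer, A.~Wigderson. Monotone circuits for connectivity require super-logarithmic depth. \emph{SIAM J. Discrete Math.} 3 (1990).
\bibitem{KLM23} N.~Keller, N.~Lifshitz, O.~Marcus. Sharp hypercontractivity for global functions. arXiv:2307.01356.
\bibitem{KTR22} J.~Kim, M.~Tawarmalani, J.-P.~P. Richard. Convexification of permutation-invariant sets and an application to sparse principal component analysis. \emph{Math. Oper. Res.} 47 (2022).
\bibitem{KL26} P.~K. Kothari, A.~D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
\bibitem{KMR17} P.~K. Kothari, R.~Meka, P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC} 2017.
\bibitem{LRS15} J.~R. Lee, P.~Raghavendra, D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC} 2015.
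\bibitem{LRST14} J.~R. Lee, P.~Raghavendra, D.~Steurer, N.~Tan. On the power of symmetric LP and SDP relaxations. \emph{CCC} 2014.
\bibitem{OWWZ14} R.~O'Donnell, J.~Wright, C.~Wu, Y.~Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. \emph{SODA} 2014.
\bibitem{Pas14} K.~Pashkovich. Tight lower bounds on the sizes of symmetric extensions of permutahedra and similar results. \emph{Math. Oper. Res.} 39 (2014).
\bibitem{Pok26} S.~Pokutta. (Approximate) symmetric extension complexity of the spanning tree polytope. arXiv:2606.17017.
\bibitem{Rot17} T.~Rothvo{\ss}. The matching polytope has exponential extension complexity. \emph{J. ACM} 64 (2017).
\bibitem{Sag01} B.~E. Sagan. \emph{The Symmetric Group}. Second edition, Springer, 2001.
\bibitem{Yan91} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43 (1991).
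\end{thebibliography}

\end{document}
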